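\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathsf A}
\newcommand{\n}{\mathbf n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On orbital instability of charged solitary waves of nonlinear Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
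We couple a nonlinear Dirac equation in $\R^3$ to Maxwell's equations. For any smooth phase invariant self-interaction and any nonzero charge, every solitary wave with frequency $0<|\omega|<m$ has infinitely many growing modes and is orbitally unstable. The cause is radiation by modes of negative energy. No symmetry, smallness or Fermi golden rule is assumed.
\end{abstract}

\section{Introduction}

Our subject is a Dirac field $\psi:\R\times\R^3\to\C^4$ which interacts with itself and with its own electromagnetic field. In the Coulomb gauge the equations are
\begin{equation}\label{MD}
\begin{aligned}
&i\partial_t\psi=\alpha\cdot(p-eA)\psi+m\beta\psi+eA_0\psi+\partial_{\bar\psi}F(\psi),\\
&A_0=e(-\Delta)^{-1}|\psi|^2,\qquad(\partial_t^2-\Delta)A=e\,\mathsf P(\psi^*\alpha\psi),\qquad\operatorname{div}A=0 .
\end{aligned}
\end{equation}
Here $p=-i\nabla$, $\alpha_j=\left(\begin{smallmatrix}0&\sigma_j\\ \sigma_j&0\end{smallmatrix}\right)$, $\beta=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and $\mathsf P$ projects on divergence free fields. A \emph{solitary wave} is a solution $\psi=e^{-i\omega t}\phi(x)$, $A=\A(x)$.

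Such waves were proposed as classical models of charged particles with spin, held together by the self-interaction $F$. The main example is the charged Soler model, $F=-\frac12(\psi^*\beta\psi)^2$ with $0<\omega<m$; see \cite{So,Ra}, and \cite{DX} for existence results in related nonlinear models. For $F=0$ the waves were found numerically in \cite{Wa,Li}. They were constructed in \cite{EGS} for $-m<\omega<0$ and in \cite{Ab} for $|\omega|<m$; see also \cite{CS,Nol}. We ask whether any choice of $F$ makes such a particle stable.

Let $\mathcal H^s=H^s\times H^{s+1}\times H^s$ be the space of data $(\psi,A,\partial_tA)$, the last two being divergence free. For $s\ge2$ the system \eqref{MD} is semilinear and locally well posed in $\mathcal H^s$. Let $\mathcal O$ be the orbit of $(\phi,\A,0)$ under phase shifts, translations and the rotations which preserve $F$.

\begin{definition}[Orbital stability]\label{def:orb}
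The wave is \emph{orbitally stable} if, for some $s\ge2$, the following holds. For each $\epsilon>0$, all solutions which start close enough to $(\phi,\A,0)$ in $\mathcal H^s$ stay within $\mathcal H^0$ distance $\epsilon$ of $\mathcal O$ at all positive times at which they exist.
\end{definition}

The existing theory concerns models with no dynamical electromagnetic field. For $e=0$, small waves of Soler type are spectrally stable or unstable according to the power of the nonlinearity \cite{BC,CGG}, and \cite{BCu} proves asymptotic stability in a symmetry class under spectral hypotheses. Spectral stability of small waves of the Dirac--Coulomb system is argued in \cite{CZ}. For recent numerics on the Dirac--Klein--Gordon system see \cite{CRR}. For \eqref{MD} the stability question is raised in \cite{CS}, where small waves are expected to behave like their nonrelativistic limit. We know of no published theorem which decides it for any wave. Our answer is negative.

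\begin{theorem}\label{th:main}
Assume (H1)--(H3) of Section \ref{sec:hyp}: $F$ is smooth, phase invariant and of order at least four at $0$, $e\ne0$, and $0<|\omega|<m$. Then the solitary wave is orbitally unstable. More precisely, for every $s\ge2$ there is a solution on $(-\infty,0]$ which at $t=0$ has positive $\mathcal H^0$ distance from $\mathcal O$, and for which
\[
(e^{i\omega t}\psi,A,\partial_tA)\to(\phi,\A,0)\quad\text{exponentially in $\mathcal H^s$ as $t\to-\infty$.}
\]
\end{theorem}

This follows from a result on the linearization $\mathcal L$ at the wave, written in \eqref{eq:L}.

\begin{theorem}\label{th:spec}
Under (H1)--(H3), $\mathcal L$ has a sequence of eigenvalues with positive real part which converges to $-i(m+\omega)$. The eigenfunctions belong to every $\mathcal H^s$.
\end{theorem}

\begin{remark}
The charge may be arbitrarily small. So a wave of the Soler model with $0<\omega<m$, even if spectrally stable at $e=0$, has no stable continuation to small $e\neq0$. The choice $F=0$ is allowed, so the positive frequency waves of \cite{Ab} are unstable too.
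\end{remark}

\begin{remark}
We do not treat $\omega=0$, where two thresholds of $\mathcal L$ coincide, or frequencies outside the open gap. The proof gives no lower bound on the growth rates.
\end{remark}

Our starting point is the idea of Cuccagna and Maeda \cite{CM}. They suppose that a standing wave of the NLS which is not trapped by the energy is stable, and reach a contradiction because radiation can only carry off positive energy. (For rotating stars the same mechanism appears in \cite{FrS}.) They have to assume that radiation is really emitted. This is the Fermi golden rule (FGR).

Here is the heuristic reason why the idea applies to \eqref{MD}. The Coulomb field of the wave attracts states of negative energy. So the Dirac operator in this field has eigenvalues $E_n\searrow-m$, as in a hydrogen atom. Moving charge from the level $\omega$ to a level $E_n$ lowers the energy, whatever $F$ is. Thus a charged wave is never trapped by the energy. If $j_n$ is the transition current, then to second order the frequency of the corresponding mode is
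\[
\lambda=\lambda_n+\ip{(\operatorname{curl}\operatorname{curl}-\lambda_n^2-i0)^{-1}j_n}{j_n}+\cdots,\qquad\lambda_n=\omega-E_n .
\]
The imaginary part of the second term is a square. If it is positive, $e^{-i\lambda t}$ grows. But there is no small parameter, and we cannot check the FGR for any single $n$.

We use instead that there are infinitely many modes, and argue by contradiction. If only finitely many grow, then all the others are real and do not radiate. We deduce that, up to finitely many linear conditions, light of frequency near $m+\omega$ produces no negative energy radiation when it hits the wave. By analyticity this persists at high frequency. There it says that an attenuated X-ray transform of $\phi$ vanishes, and this forces $\phi=0$.

Several tools are borrowed. The periodic limit in Lemma \ref{lem:ryd} is a rigorous form of quantum defect theory \cite{Se}. For related threshold results see \cite{FS,Wang}. A Coulomb tail acts as a mirror in the same way in the superradiant instability of \cite{DDR}. Other sources are named where they are used.

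Section \ref{sec:hyp} reduces Theorem \ref{th:spec} to two propositions. Section \ref{sec:res} collects facts on the Dirac operator, one of which is proved in the Appendix. Section \ref{sec:thr} contains the argument which replaces the FGR. The two propositions are proved in Sections \ref{sec:A} and \ref{sec:B}, and Theorem \ref{th:main} in Section \ref{sec:nl}.

\section{Hypotheses and statements}\label{sec:hyp}

\begin{itemize}
\item[(H1)] $F\in C^\infty(\C^4,\R)$, $F(e^{i\theta}\psi)=F(\psi)$ for real $\theta$, and $F(\psi)=O(|\psi|^4)$ at $0$.
\item[(H2)] $e\ne0$, and $e^{-i\omega t}\phi$ is a solitary wave with $0\ne\phi\in H^2$ and $\A\in\dot H^1$.
\item[(H3)] $0<|\omega|<m$.
\end{itemize}
After a rescaling, which changes $F$, we have $m=e=1$. Put $r=|x|$. The equation for $\phi$ is a free Dirac equation with $\omega$ in the gap, plus a bounded potential which vanishes at infinity. By ellipticity and the standard Combes--Thomas estimate there is $\delta_0\in(0,1)$ with $|\partial^\gamma\phi|\lesssim e^{-2\delta_0r}$ for all $\gamma$. The current $\phi^*\alpha\phi$ is divergence free, so it has mean zero. Hence $V=(-\Delta)^{-1}|\phi|^2>0$ and $\A=(-\Delta)^{-1}(\phi^*\alpha\phi)$ satisfy
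\begin{equation}\label{eq:tails}
V=\frac Zr+O(r^{-2}),\qquad|\partial^\gamma V|\lesssim\jx^{-1-|\gamma|},\qquad|\partial^\gamma\A|\lesssim\jx^{-2-|\gamma|},
\end{equation}
where $Z=\|\phi\|^2/4\pi>0$. We set
\[
H=\alpha\cdot(p-\A)+\beta+V,\qquad R(E)=(H-E)^{-1},\qquad R_\pm(E)=R(E\pm i0).
\]
Let $\bar Hv=\overline{H\bar v}$, with resolvents $\bar R$, $\bar R_\pm$. The matrix $\operatorname{diag}(\sigma_2,\sigma_2)$ conjugates $\bar H$ to $H$ with $-\A$ in place of $\A$. So all our results on $H$ hold for $\bar H$.

The product $\ip\cdot\cdot$ of $L^2$ is linear in the first entry, and $\|\cdot\|$ is its norm. We write $L^{2,s}=\jx^{-s}L^2$, $H^{1,s}=\jx^{-s}H^1$ and
\[
X_\delta=e^{-\delta r}L^2,\qquad\X=\bigcap_{\delta<\delta_0}X_\delta,\qquad\X^1=\{v\in\X:\nabla v\in\X\}.
\]
\emph{Finitely meromorphic} means meromorphic with principal parts of finite rank. We use the following facts from \cite{GS}. A finitely meromorphic Fredholm family $S$ on a connected set, invertible at one point, has a finitely meromorphic inverse. Its multiplicity $\frac1{2\pi i}\operatorname{tr}\oint S'S^{-1}$ at a point is an integer, additive under products, and nonnegative if $S$ is holomorphic there.

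We first linearize in the gauge in which $A_0$ is not perturbed. Take
\begin{equation}\label{eq:ansatz}
\psi=e^{-i\omega t}(\phi+\eta),\qquad\eta=e^{-i\lambda t}u+e^{i\bar\lambda t}\bar v,\qquad A=\A+2\Re(e^{-i\lambda t}a).
\end{equation}
Let $Ba=(\alpha\cdot a)\phi$, and let $D_1\eta+D_2\bar\eta$ be the differential of $\partial_{\bar\psi}F$ at $\phi$. Then $D_1$ is Hermitian and $D_2$ is symmetric. The linearized equations are
\begin{equation}\label{eq:modes}
\begin{aligned}
(H-\omega-\lambda)u&=Ba-D_1u-D_2v,\\
(\operatorname{curl}\operatorname{curl}-\lambda^2)a&=B^*u+\bar B^*v,\\
(\bar H-\omega+\lambda)v&=\bar Ba-\bar D_2u-\bar D_1v .
\end{aligned}
\end{equation}
The right side is $\B(u,a,v)$, where $\B(x)$ is a Hermitian matrix whose $aa$ block is zero. Also $|\partial^\gamma\B|\lesssim e^{-2\delta_0r}$. A \emph{growing mode} is a nonzero solution in $H^\infty$ with $\Im\lambda>0$.

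For $\Im\lambda>0$ the inverse of $\operatorname{curl}\operatorname{curl}-\lambda^2$ is
\[
G(\lambda)=(1+\lambda^{-2}\nabla\operatorname{div})(-\Delta-\lambda^2)^{-1}.
\]
As a map $X_{\delta_0}\to X_{-\delta_0}$ it is holomorphic for $\Im\lambda>-\delta_0$, $\lambda\ne0$. Its norm is $O(1/\lambda)$ for real $\lambda\ge1$, by Agmon's bound $\|\partial^\gamma(-\Delta-\lambda^2-i0)^{-1}\|_{L^{2,1}\to L^{2,-1}}\lesssim\lambda^{|\gamma|-1}$, $|\gamma|\le2$ \cite{Ag}. For $\lambda>0$, $\Im\ip{Gj}j$ is a positive multiple of $\int_{|\xi|=\lambda}|\xi\times\hat j(\xi)|^2$. By Lemma \ref{lem:cont}, $R_\pm(E):X_{\delta_0}\to X_{-\delta_0}$ exist for real $E$ outside a countable set.

By a \emph{direction} we mean a unit vector $\n\in\R^3$ orthogonal to $\mathbf e_3$.

\begin{definition}\label{def:dark}
Distinct directions $\n_1,\dots,\n_N$ are \emph{dark} at $\lambda>1+\omega$ if there are $c\in\C^N\setminus\{0\}$ and $(u,a,v)\in X_{-\delta_0}$ such that, with $(f_1,j,f_2)=\B(u,a,v)$,
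\begin{equation}\label{eq:dark}
\begin{aligned}
&u=R_+(\omega+\lambda)f_1,\qquad a=\sum_kc_ke^{i\lambda\n_k\cdot x}\mathbf e_3+G(\lambda)j,\\
&v=\bar R_-(\omega-\lambda)f_2=\bar R_+(\omega-\lambda)f_2 .
\end{aligned}
\end{equation}
\end{definition}

The last equality says that the incoming light produces no radiation in the negative energy component $v$.

\begin{proposition}\label{prop:A}
Suppose that there is no growing mode with $\lambda$ in some neighborhood of $1+\omega$. Then there is $N$ such that any $N$ distinct directions are dark at all $\lambda>1+\omega$ outside a countable set.
\end{proposition}

\begin{proposition}\label{prop:B}
There is no $N$ with this property.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:spec}]
By the two propositions there are growing modes with $\lambda\to1+\omega$. We pass to the Coulomb gauge. For the real perturbation $(\eta,A')$ in \eqref{eq:ansatz}, $A'=A-\A$, put $\chi=\Delta^{-1}\operatorname{div}A'$. Replace it by $(\eta-i\chi\phi,A'-\nabla\chi)$, so that $A_0$ is perturbed by $\partial_t\chi$. The divergence of Amp\`ere's law and conservation of charge show that $\Delta\partial_t\chi+2\Re\phi^*\eta$ is constant in time. It vanishes at $t=-\infty$, hence always. So we have a solution of the linearization of \eqref{MD}, lying in every $\mathcal H^s$. If it were zero, the same identity would give $\partial_t\chi=0$, so $\chi=0$ and the mode would be zero. Thus $-i\lambda$ is an eigenvalue of $\mathcal L$.
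\end{proof}

\section{The Dirac operator in the field of the wave}\label{sec:res}

Write $H=H_0+\mathcal V$ with $H_0=\alpha\cdot p+\beta$. Then $\mathcal V=(-\Delta)^{-1}\varrho$ for a matrix $\varrho$ with $|\partial^\gamma\varrho|\lesssim e^{-2\delta_0r}$.

\begin{lemma}\label{lem:cont}
$R_\pm:X_{\delta_0}\to X_{-\delta_0}$ extend from $\pm\Im E>0$ to a neighborhood of $\R\setminus\{1,-1\}$ as finitely meromorphic families of compact operators.
\end{lemma}

\begin{proof}
This is clear in the gap. Elsewhere we use distortion in momentum space, as in \cite{Na}. Let $\Phi_\theta(p)=p+\theta p/\langle p\rangle$, with Jacobian $J_\theta$. For small real $\theta$, conjugate $H$ by the unitary map $\hat f\mapsto\hat f_\theta=J_\theta^{1/2}\hat f\circ\Phi_\theta$. We get $H_\theta=\alpha\cdot\Phi_\theta+\beta+\mathcal V_\theta$, where $\mathcal V_\theta$ has the kernel
\[
c\,J_\theta(p)^{1/2}J_\theta(q)^{1/2}\,\frac{\hat\varrho(\xi)}{\xi\cdot\xi},\qquad\xi=\Phi_\theta(p)-\Phi_\theta(q).
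\]
Since $|\xi-(p-q)|\le|\theta|\min(|p-q|,2)$, the kernel is holomorphic for small complex $\theta$ and is $O(|p-q|^{-2}\langle p-q\rangle^{-4})$. So $\mathcal V_\theta$ is bounded. It is relatively compact, as one sees by cutting off small $|p-q|$ and large $|q|$. The essential spectrum of $H_\theta$ therefore consists of the two curves $\pm(1+|p|^2(1+\theta/\langle p\rangle)^2)^{1/2}$. For imaginary $\theta\ne0$ they meet $\R$ only at $\pm1$, and they change sides with the sign of $\Im\theta$.

For $f,g\in X_{\delta_0/2}$ the vectors $f_\theta,g_\theta$ are holomorphic in small $\theta$. The formula $\ip{R(E)f}g=\ip{(H_\theta-E)^{-1}f_\theta}{g_{\bar\theta}}$ now gives the continuations as maps $X_{\delta_0/2}\to X_{-\delta_0/2}$. Compactness follows from $(H-E)R_\pm=1$ and ellipticity.
\end{proof}

Near the threshold $-1$ we use the variable $\nu$, with $\Re\nu$ large, defined by
\[
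E(\nu)=-\nu(\nu^2+Z^2)^{-1/2}=-1+\tfrac12Z^2\nu^{-2}+O(\nu^{-4}).
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:ryd}
There are an open interval $I\subset(0,1)$ and a family $R_\infty(\tau):L^{2,1}\to L^{2,-1}$, meromorphic in $\C$ with only real poles, such that $R_\infty(\tau)^*=R_\infty(\bar\tau)$, $(H+1)R_\infty(\tau)=1$, and the following hold.
\begin{itemize}
\item[(a)] $R(E(\nu+n))\to R_\infty(\cot\pi\nu)$ in norm as the integer $n\to\infty$, locally uniformly for $\nu\in\Omega=(\C\setminus\R)\cup(I+\Z)$.
\item[(b)] If $f\in\X$ and $\Im\tau>0$, then $\Im\ip{R_\infty(\tau)f}f\ge0$. Equality implies $R_\infty(\tau)f\in\X^1$. In particular $R_\infty(\tau)f\in\X^1$ if it does not depend on $\tau$.
\item[(c)] If $v\in L^2$ and $(H+1)v\in\X$, then $v\in\X^1$.
\end{itemize}
\end{lemma}

We also need a space in which $H+1$ has closed range. Let $\varepsilon=\delta_0/30$. Let $v_\ell$ be the projection of $v$ on spherical harmonics of degree $\ell$, and put
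\[
\|v\|_Y^2=\sum_\ell\|\mathsf w(r,\ell)v_\ell\|^2,\qquad\mathsf w(r,\ell)=(1+\varepsilon r/2)\,e^{2(\varepsilon r-\ell)_+}.
\]
Let $Y^1=\{v\in Y:\alpha\cdot p\,v\in Y\}\subset H^1$. Functions with compact support are dense in $Y^1$, since multiplication by $x/r$ changes $\ell$ by one and so is bounded in $Y$. From now on $\delta=\delta_0/2$. Then
\[
X_\delta\subset Y\subset L^{2,1},\qquad L^{2,-1}\subset Y^*\subset X_{-\delta}.
\]

Recall \cite[\S4.6]{Th} that two-spinors split into channels $\kappa\in\Z\setminus\{0\}$, with $\ell\in\{|\kappa|,|\kappa|-1\}$. The operator $\sigma\cdot p$ maps the channel $\kappa$ to $-\kappa$. Up to a phase, it acts on $r$ times the radial part as $\partial_r+\kappa/r$.

\begin{lemma}\label{lem:Y}
$H+1:Y^1\to Y$ has closed range and finite dimensional kernel.
\end{lemma}

\begin{proof}
The weight $\mathsf w(r,|\kappa|)$ gives an equivalent norm. It conjugates $\partial_r+\kappa/r$ to $\partial_r-q$, with $q=\partial_r\log\mathsf w-\kappa/r$. If $\kappa<0$, then $q\ge\varepsilon$. If $\kappa>0$, then $q\le-\varepsilon/2$ for $r<\kappa/\varepsilon$ and $q\ge\varepsilon$ for $r>\kappa/\varepsilon$. In both cases
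\[
\Re\int_0^\infty(qy-y')\,\bar y\operatorname{sign}q\,dr\ge\frac\varepsilon2\int_0^\infty|y|^2dr\qquad\text{for }y\in H^1_0(0,\infty),
\]
since the jump contributes $|y(\kappa/\varepsilon)|^2$. So $\|w\|_Y\lesssim\|\sigma\cdot p\,w\|_Y$. As $(H_0+1)v=(2v_1+\sigma\cdot p\,v_2,\ \sigma\cdot p\,v_1)$, we get $\|v\|_{Y^1}\lesssim\|(H_0+1)v\|_Y$.

It remains to see that $\mathcal V:Y^1\to Y$ is compact. On a ball the weights are bounded and Rellich's theorem applies. For large $r$, split $\varrho$ at the radius $r/10$. By the Legendre expansion, the inner part contributes $\sum_k\mathcal V_k$, where $\mathcal V_k$ is a spherical harmonic of degree $k$ and size $O(10^{-k}/r)$. It changes $\ell$ by at most $k$. So on the sphere of radius $r$ the weighted norm of this part is $\lesssim r^{-1}\sum_k(2k+1)e^{2k}10^{-k}$. The outer part is $O(e^{-\delta_0r/10})$, and the ratio of two weights is at most $e^{2\varepsilon r}$. Both norms tend to $0$ as $r\to\infty$.
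\end{proof}

The last lemma is a standard unique continuation result, compare \cite{Je}.

\begin{lemma}\label{lem:uc}
Let $v\in H^1$ and $|\alpha\cdot p\,v|\le C|v|$. If $e^{Kr^2}v\in L^2$ for all $K$, or if $v$ vanishes on a ball, then $v=0$.
\end{lemma}

\begin{proof}
For radial $\Phi$ and $q=\Phi'-\kappa/r$ we have $q^2+q'\ge\Phi''+\Phi'/r-1/(4r^2)$. By Hardy's inequality in each channel, $\int(\Phi''+\Phi'/r)|e^\Phi v|^2\le\|e^\Phi\alpha\cdot p\,v\|^2$. In the first case take $\Phi=Kr^2$ with $K$ large. In the second, center the ball at $0$, take $\Phi=K/r$, cut $v$ off at any large radius and let $K\to\infty$.
\end{proof}

\section{Dissipative perturbations at the threshold}\label{sec:thr}

Let $W(z):X_{-\delta_0}\to X_{\delta_0}$ be finitely meromorphic near $z=0$, and put
\[
T(z)=H+1+z-W(z).
\]
We call a meromorphic germ $g$ at $0$, with values in $X_{\delta_0}$, \emph{radiative} if for small real $z\ne0$
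\[
\Im\ip{W(z)v}v=0\quad\Longrightarrow\quad\ip{g(z)}v=0 .
\]

\begin{proposition}\label{prop:thr}
Assume that $\Im\ip{W(z)v}v\ge0$ for all $v$ and small real $z\ne0$. Assume that $T(z)$ is injective on $H^1$ for all small $z$ with $\Im z>0$. Then there is $N$ such that any $N$ radiative germs are linearly dependent modulo $T(z)H^1$ at every small $z\ne0$.
\end{proposition}

\begin{proof}
For small $z\notin[0,\infty)$ the operator $T(z):H^1\to L^2$ is Fredholm of index $0$. So it is invertible for $\Im z>0$, and its inverse is meromorphic in the slit disc.

\emph{Step 1: removal of poles and kernels at $z=0$.}
We multiply $T$ by factors
\[
\mathcal E_\pm(z)=1+(z^{\pm1}-1)\ip\cdot l\,y,\qquad y\in\X^1,\quad l\in\X,\quad\ip yl=1,
\]
with $l\in\X^1$ for factors on the left. They are invertible for $z\neq0$. The product has the same form as $T$, with a new $W:X_{-\delta'}\to X_{\delta'}$ for all $\delta'<\delta_0$.

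If $W$ has a pole with leading coefficient $\sum_k\ip\cdot{l_k}e_k$, the $l_k$ being independent, choose $y\in C_c^\infty$ with $\ip y{l_k}=\delta_{k1}$. Multiplying on the right by $\mathcal E_+$, with $l=l_1$, lowers the rank of this coefficient. After finitely many steps $W$ is holomorphic.

If now $T(0)y=0$ with $y\in L^2$ and $\|y\|=1$, then $y\in\X^1$ by Lemma \ref{lem:ryd}(c). With $l=y$, the family $T\mathcal E_-$ is again holomorphic. This can be repeated only finitely often. Indeed, by Lemma \ref{lem:Y} there is $S:Y\to Y^1$ such that $ST(z)$ is Fredholm of index $0$ in a disc about $0$. At some point of this disc $T(z)$ is injective. After a finite rank change of $S$, the operator $ST(z)$ is invertible there. The multiplicity of $ST$ at $0$ is then finite and nonnegative, and each factor $\mathcal E_-$ lowers it by one.

We apply this procedure first to $T(\bar z)^*$, which produces factors on the left, and then to $T(z)$. A factor on the right does not shrink $T(0)H^1$, since it does not change $T(0)$ on $y^\perp$. We obtain a holomorphic family
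\[
\hat T(z)=\mathcal E_L(z)T(z)\mathcal E_R(z)=H+1+z-\hat W(z)
\]
such that $\hat T(0)$ and $\hat T(0)^*$ have no kernel in $L^2$. By Lemma \ref{lem:Y}, both $\hat T(z)$ and $\hat T(\bar z)^*$ have holomorphic left inverses $Y\to Y^1$ near $0$. Call the first one $L(z)$. The second gives, by duality, a holomorphic right inverse $J(z)$ of $\hat T(z):Y^*\to(Y^1)^*$.

\emph{Step 2: the energy inequality.}
We claim that for small $z$, and $v\in Y^*$ with $\hat T(z)v\in L^2$,
\begin{equation}\label{eq:flux}
\Im\ip{\hat W(z)v}v\ge-C\|v\|_{Y^*}\big(\|\hat T(z)v\|+|\Im z|\,\|v\|_{Y^*}\big).
\end{equation}
Suppose first that $z\ne0$ is real and $\hat T(z)v=0$. Then $\tilde v=\mathcal E_Rv$ solves $T\tilde v=0$, and $\tilde v-v\in\X^1$. Adding an element of $\X^1$ to $v$ does not change $\Im\ip{(H+1+z)v}v$. Hence $\Im\ip{\hat Wv}v=\Im\ip{W\tilde v}{\tilde v}\ge0$. The projections $1-J\hat T$ on $\ker\hat T$ are continuous in $z$, so this sign persists at $z=0$. For general $z$ and $v$, apply it to $(1-J\hat T)(\Re z)v$. This vector differs from $v$ in $Y^*$ by $O(\|\hat T(z)v\|+|\Im z|\|v\|_{Y^*})$, and \eqref{eq:flux} follows.

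For $v\in H^1$ we have $\Im\ip{\hat Wv}v=\Im z\,\|v\|^2-\Im\ip{\hat Tv}v$. If $\Im z<0$, \eqref{eq:flux} gives
\[
|\Im z|\,\|v\|^2\le C|\Im z|\,\|v\|_{Y^*}^2+C\|\hat T(z)v\|\,\|v\| .
\]
It follows that $\|\hat T(z)v\|\ge c|\Im z|\,\|v\|$ for small $z$ with $\Im z<0$. Otherwise, since $H^1$ embeds compactly in $Y^*$, a sequence of normalized counterexamples with $z\to0$ would have a nonzero weak limit in $L^2\cap\ker\hat T(0)$.

So in a small slit disc all poles of $T^{-1}$ are real and simple. Let $z_0$ be one of them and let $g$ be radiative. If $v\in H^1$ and $T(z_0)^*v=0$, then $\Im\ip{W(z_0)v}v=0$, so $\ip{g(z_0)}v=0$ when $z_0$ is small. Thus $g(z_0)$ is in the range of $T(z_0)$, which the residue annihilates. Hence $T^{-1}g$ has no poles in a slit disc.

Let $\mathcal M$ be the space of holomorphic germs $g$ with values in $\X$ such that $\hat T^{-1}g$ is holomorphic in a slit disc. We have shown that if $g$ is radiative, then $z^k\mathcal E_Lg\in\mathcal M$ for large $k$.

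\emph{Step 3: the limit problem.}
The operator $R_\infty(\tau)\hat W(0)$ is compact on $X_{-\delta}$. Let $\Im\tau>0$ and $v=R_\infty(\tau)f$ with $f=\hat W(0)v$. Then $v\in L^{2,-1}\subset Y^*$, $f\in\X$ and $\hat T(0)v=0$. So $\Im\ip fv\ge0$ by \eqref{eq:flux}. By Lemma \ref{lem:ryd}(b) we get $v\in\X^1$, and so $v=0$. Therefore
\[
\mathcal R(\tau)=\big(1-R_\infty(\tau)\hat W(0)\big)^{-1}R_\infty(\tau)
\]
is finitely meromorphic away from the real poles of $R_\infty$. Let $\X_0\subset\X$ be the common kernel of its principal parts at $\tau=\pm i$. It has finite codimension, which we call $N-1$.

We claim that
\begin{equation}\label{eq:key}
g\in\mathcal M,\quad g(0)\in\X_0\quad\Longrightarrow\quad g(0)\in\hat T(0)\X^1 .
\end{equation}
Let $h(\nu)$ be the value of $\hat T^{-1}g=(1-R\hat W)^{-1}Rg$ at $z=-1-E(\nu)$. By Lemma \ref{lem:ryd}(a),
\[
h(\nu+n)\to\mathcal R(\cot\pi\nu)g(0)\quad\text{in }X_{-\delta},
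\]
locally uniformly on $\Omega$ minus a discrete subset. This set contains the boundaries of arbitrarily large rectangles. For large $n$, $h(\cdot+n)$ is holomorphic inside any one of them. By the maximum principle the limit is an entire function of $\nu$ of period $1$.

Now $\cot\pi\nu$ maps $\C/\Z$ conformally onto the Riemann sphere minus $\{\pm i\}$. As $g(0)\in\X_0$, the function $\mathcal R(\tau)g(0)$ is holomorphic on the whole sphere. So it is a constant $v$, and $v=R_\infty(\tau)(\hat W(0)v+g(0))$ for all $\tau$. By Lemma \ref{lem:ryd}(b), $v\in\X^1$. Since $\hat T(0)v=g(0)$, this proves \eqref{eq:key}.

\emph{Step 4: vanishing to all orders.}
Put $\Pi(z)=1-\hat T(z)L(z)$, so that $\ker\Pi(z)=\hat T(z)Y^1$. For $g_1,\dots,g_N\in\mathcal M$ consider the holomorphic function
\[
\Pi g_1\wedge\dots\wedge\Pi g_N
\]
with values in $\bigwedge^NY$. After a constant change of basis, $g_1(0)\in\X_0$. By \eqref{eq:key}, $g_1(0)=\hat T(0)v$ with $v\in\X^1$. Then $z^{-1}(g_1-\hat Tv)\in\mathcal M$. Putting this germ in place of $g_1$ divides the wedge product by $z$. This can be repeated indefinitely, so the wedge product is identically zero. Thus the $g_k(z)$ are dependent modulo $\hat T(z)Y^1$. Undoing $\mathcal E_L$ and $\mathcal E_R$ completes the proof.
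\end{proof}

\section{Proof of Proposition \ref{prop:A}}\label{sec:A}

We eliminate $\mathbf y=(u,a)$ from \eqref{eq:modes}. Let $\B_{jk}$, $j,k=1,2$, be the blocks of $\B$ for the splitting $(\mathbf y,v)$. Put
\[
\mathcal G(\lambda)=\operatorname{diag}(R_+(\omega+\lambda),G(\lambda)),\qquad M(\lambda)=1-\mathcal G(\lambda)\B_{11}.
\]
By (H3), $1+2\omega\ne\pm1$. So $\mathcal G$ is finitely meromorphic in the upper half plane and near $\lambda=1+\omega$. The square of $\mathcal G\B_{11}$ is compact on $X_{-\delta_0}$, because the $aa$ block of $\B$ is zero. Also $M$ is invertible for large positive $-i\lambda$. Hence $M^{-1}$ is finitely meromorphic. With $z=\lambda-1-\omega$ and $\mathbf y_\n=(0,e^{i\lambda\n\cdot x}\mathbf e_3)$, set
\[
W=\B_{22}+\B_{21}M^{-1}\mathcal G\B_{12},\qquad T=\bar H+1+z-W,\qquad g_\n=\B_{21}M^{-1}\mathbf y_\n .
\]

We check the hypotheses of Proposition \ref{prop:thr}. Given $v$, let $\mathbf y=M^{-1}\mathcal G\B_{12}v$ and $\mathbf j=\B_{11}\mathbf y+\B_{12}v$, so that $\mathbf y=\mathcal G\mathbf j$. If $\Im z>0$, $0\ne v\in H^1$ and $Tv=0$, then $(\mathbf y,v)\in L^2$ solves \eqref{eq:modes}. By iteration it is in $H^\infty$, so it is a growing mode. Thus $T(z)$ is injective for small $z$ with $\Im z>0$.

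For real $z$, since $\B$ is Hermitian,
\[
\Im\ip{Wv}v=\Im\ip{\mathbf y}{\mathbf j-\B_{11}\mathbf y}=\Im\ip{\mathcal G\mathbf j}{\mathbf j}\ge0 .
\]
This is the positivity of the radiated energy. If equality holds, then $\mathcal G^*\mathbf j=\mathcal G\mathbf j=\mathbf y$. Also $\ip{\mathbf y_\n}{\mathbf j}=0$, by the formula for $\Im G$ and $\mathbf e_3\perp\n$. With $\mathbf y'=M^{-1}\mathbf y_\n=\mathbf y_\n+\mathcal G\B_{11}\mathbf y'$ we get
\[
\ip{g_\n}v=\ip{\mathbf y'}{\mathbf j-\B_{11}\mathbf y}=\ip{\mathbf y_\n}{\mathbf j}+\ip{\B_{11}\mathbf y'}{\mathcal G^*\mathbf j-\mathbf y}=0 .
\]
So every $g_\n$ is radiative. Let $N$ be given by Proposition \ref{prop:thr}, and fix distinct $\n_1,\dots,\n_N$.

Put $\mathbf G=\operatorname{diag}(\mathcal G(\lambda),\bar R_-(\omega-\lambda))$. As for $M$, the inverse of $1-\mathbf G\B$ is meromorphic in the upper half plane and across $(1+\omega,\infty)\setminus\{1-\omega\}$. Let $f^{(k)}$ be the last component of $\B(1-\mathbf G\B)^{-1}(\mathbf y_{\n_k},0)$, and let
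\[
d_k(\lambda)=\big(\bar R_+(\omega-\lambda)-\bar R_-(\omega-\lambda)\big)f^{(k)}(\lambda).
\]
Outside a countable set, the directions are dark at $\lambda$ exactly when $d_1\wedge\dots\wedge d_N=0$. This function is meromorphic on a connected neighborhood of the half line $(1+\omega,\infty)$, indented above $1-\omega$ if $\omega<0$. The indentation can be arbitrarily small. So it suffices to prove darkness for small $z>0$ outside a countable set.

For such $z$ there are $c\neq0$ and $v\in H^1$ with $Tv=\sum c_kg_{\n_k}$. Put $\mathbf y=M^{-1}(\sum c_k\mathbf y_{\n_k}+\mathcal G\B_{12}v)$. Then the first line of \eqref{eq:dark} holds, and $(\bar H-E)v=f_2$ with $E=\omega-\lambda$. If $E$ is not an eigenvalue of $\bar H$, then
\[
\bar R(E\pm i\epsilon)f_2=v\pm i\epsilon\bar R(E\pm i\epsilon)v\to v\quad\text{as }\epsilon\to0 .
\]
This is the second line of \eqref{eq:dark}. \qed

\section{Proof of Proposition \ref{prop:B}}\label{sec:B}

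We let $\lambda\to\infty$ in \eqref{eq:dark}. The terms $D_1$, $D_2$ do not become small in this limit, so we need an estimate with a large parameter. Put $\chi=r/(1+r)$, $|u|_E^2=|\nabla u|^2+E^2|u|^2$, and
\[
[u]_\pm=\big\|(1+r)^{\pm1}e^{K\chi}|u|_E\big\| .
\]
The next proof follows the weighted energy methods of \cite{CV,Da} and \cite{IS}.

\begin{lemma}\label{lem:high}
Let $K$ be large, let $E$ be real with $|E|\ge K^2$ and not a pole, and let $u=R_\pm(E)f$ with $f,\nabla f\in X_{\delta_0}$. Then, with $C$ independent of $K$ and $E$,
\begin{align}
&[u]_-^2\le CK^{-1}[f]_+^2+C_KE^2|\Im\ip fu|,\label{eq:high1}\\
&\|(\partial_r+r^{-1}-ik)u\|\le C([f]_++[u]_-),\label{eq:high2}
\end{align}
for a function $k(r)=\pm E+O(1)$.
\end{lemma}

\begin{proof}
We work with $u=R(E\pm i\epsilon)f$, which is in $H^2$ and decays exponentially, and let $\epsilon\to0$ at the end. Let $k^2=(E\pm i\epsilon-Z/(1+r))^2-1$ with $\Im k>0$. Squaring the Dirac equation and using \eqref{eq:tails}, we find
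\[
(-\Delta-k^2)u=h,\qquad|h|\lesssim|f|_E+\chi'|u|_E .
\]
Below, $|\cdot|$ applied to $y$ and similar functions of $r$ is the norm of $L^2(S^2)$. We write $\mathsf a=r^{-2}|\nabla_{S^2}y|^2$.

For $y=re^{K\chi}u$ we have
\[
-y''+2K\chi'y'-r^{-2}\Delta_{S^2}y-k^2y=\tilde h:=re^{K\chi}h+O(K^2\chi')y .
\]
Put $q=\Re k^2$ and integrate the derivative of $\chi(|y'|^2+q|y|^2-\mathsf a)$. This gives
\begin{multline*}
\int\Big(\chi'|y'|^2+(\chi q)'|y|^2+(2\chi/r-\chi')\mathsf a+4K\chi\chi'|y'|^2\Big)dr\\
\le2\int\chi\big(|\tilde h|+|\Im k^2|\,|y|\big)|y'|\,dr .
\end{multline*}
Here $(\chi q)'\ge\chi'E^2/2$ and $2\chi/r-\chi'\ge\chi'$. With Hardy's inequality near $0$, the first three terms control $[u]_-^2$. The term with $\tilde h$ is at most the fourth term plus
\[
(4K)^{-1}\int|\tilde h|^2/\chi'\,dr\lesssim K^{-1}([f]_+^2+[u]_-^2).
\]
The remaining term is at most $C_K\epsilon|E|\,\|u\|(|E|\|u\|+\|f\|)$, and $\epsilon\|u\|^2=|\Im\ip fu|$. This proves \eqref{eq:high1}.

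For $y=ru$ and $d=y'-iky$ we have $d'+ikd=-r^{-2}\Delta_{S^2}y-rh-ik'y$. Since $\Im k>0$,
\[
(|d|^2-\mathsf a)'\ge2\mathsf a/r-2|rh+ik'y|\,|d| .
\]
Multiplying by $r$ and integrating, we get $\int|d|^2dr\le4\int r^2|rh+ik'y|^2dr$. As $k'=O(\chi')$, this is \eqref{eq:high2}.
\end{proof}

For a direction $\n$ put $\Pi_\n=\frac12(1+\alpha\cdot\n)$ and $\mathcal T_\n=\n\cdot(p-\A)+V-\omega$. On each line parallel to $\n$ consider the ordinary differential equation
\begin{equation}\label{eq:transport}
\mathcal T_\n U+\Pi_\n(D_1U+D_2\bar U)=\Pi_\n\alpha_3\phi .
\end{equation}
Let $U(x,\n)$ be the solution which tends to $0$ as $\n\cdot x\to-\infty$. It exists and is unique, because the potential in $\mathcal T_\n$ only changes the phase and the other coefficients decay exponentially. It is continuous and $U=\Pi_\n U$. The limit of $|U|$ at the other end of the line exists and is continuous in $(x,\n)$. We call $\n$ \emph{transparent} if this limit is $0$ on all lines parallel to $\n$. Transparent directions form a closed set.

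\begin{lemma}\label{lem:limit}
If $\n_1,\dots,\n_N$ are dark along a sequence $\lambda\to\infty$, then one of them is transparent.
\end{lemma}

\begin{proof}
Take solutions of \eqref{eq:dark} with $|c|=1$. Their gradients are in $X_{-\delta_0}$, by ellipticity and because $G$ commutes with $\nabla$. Darkness gives $\Im\ip{f_2}v=0$. Since $\B$ is Hermitian,
\[
\Im\ip{f_1}u=\Im\big(\ip{Ba}u+\ip{\bar Ba}v\big).
\]
Let $\mathfrak n=[u]_-+[v]_-$ and $\mathfrak a=\||a|_\lambda\|_{X_{-\delta_0}}$. By \eqref{eq:high1},
\[
\mathfrak n^2\le CK^{-1}\mathfrak n^2+C_K(\mathfrak a^2+\mathfrak a\mathfrak n).
\]
Fix $K$ large. Then $\mathfrak n\lesssim\mathfrak a\lesssim\lambda+\mathfrak n/\lambda$, by the bound on $G$. So $\mathfrak n\lesssim\lambda$. Hence $u,v$ are bounded in $L^{2,-1}$ and $Gj\to0$ in $X_{-\delta_0}$.

Along a subsequence some $c_k$ has a nonzero limit. We divide by $c_k$ and put $\n=\n_k$. Along a further subsequence
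\[
e^{-i\lambda\n\cdot x}(u,a,v)\rightharpoonup(U_1,\mathbf e_3,\bar U_2).
\]
The function $e^{-i\lambda\n\cdot x}u$ solves the first equation of \eqref{eq:modes} with the operator $H-\omega-2\lambda\Pi_{-\n}$ on the left. Dividing by $\lambda$ gives $\Pi_{-\n}U_1=0$. Applying $\Pi_\n$ instead, and using $\Pi_\n\alpha\Pi_\n=\n\Pi_\n$ and $\Pi_\n\beta\Pi_\n=0$, gives
\[
\mathcal T_\n U_1+\Pi_\n(D_1U_1+D_2\bar U_2)=\Pi_\n\alpha_3\phi .
\]
The conjugate of the third equation gives the same with $U_1$ and $U_2$ exchanged.

Divide \eqref{eq:high2} by $\lambda$ and pass to the limit. We get $(\n\cdot x/r-1)U_1\in L^2$. For $v$ both signs are available, so $U_2\in L^2$. On almost every line, $U_1-U_2$ solves a homogeneous equation and is square integrable near the end $\n\cdot x=-\infty$. By Gronwall's inequality it vanishes. So $U_1=U_2$ is a solution of \eqref{eq:transport} in $L^2$. It tends to $0$ at both ends of almost every line, and $\n$ is transparent by continuity.
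\end{proof}

Suppose that $N$ has the property in Proposition \ref{prop:A}. By Lemma \ref{lem:limit}, all directions but at most $N-1$ are transparent. By closedness, all are. So the following lemma proves Proposition \ref{prop:B}. Its proof uses Novikov's complexification of the direction \cite{Nov}. The constant $\omega$ is handled by treating a momentum as a free complex parameter, a device familiar from inverse scattering at fixed energy, compare \cite{UV}.

\begin{lemma}\label{lem:xray}
If all directions are transparent, then $\phi=0$.
\end{lemma}

\begin{proof}
We work in a plane $x_3=\text{const}$ with $|x_3|$ large, and now write $x\in\R^2$. Integrating \eqref{eq:transport} from the nearer end of the line gives $|U|\lesssim e^{-\delta_0|x|}$. Put
\[
\n(\zeta)=\Big(\frac{\zeta+\zeta^{-1}}2,\frac{\zeta-\zeta^{-1}}{2i}\Big),\qquad\partial_{(\zeta)}=\zeta\,\n(\zeta)\cdot\nabla .
\]
For $|\zeta|=1$ the vector $\mathbf U=(U,\bar U)$ solves
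\begin{equation}\label{eq:sys}
\partial_{(\zeta)}\mathbf U+i(b-\zeta\omega)\Sigma\mathbf U+\mathbf d\,\mathbf U=\mathbf f,
\end{equation}
where $\Sigma=\operatorname{diag}(1,-1)$ and $b=\zeta(V-\n\cdot\A)$. The coefficients $b,\mathbf d,\mathbf f$ are polynomials in $\zeta$. For $|\zeta|\le1$ we have $|\mathbf d|+|\mathbf f|\lesssim e^{-\delta_0|x_3|-\delta_0|x|}$.

\emph{Inverting $\partial_{(\zeta)}$.} In polar coordinates $(\rho,\theta)$ for $p$, its symbol is $is_\zeta$ with $s_\zeta=\frac\rho2(e^{i\theta}+\zeta^2e^{-i\theta})$. For $|\zeta|<1$ let $\mathsf K_\zeta$ be the multiplier $1/(is_\zeta)$. If $h_k(\rho)$ are the Fourier coefficients of $h$ in $\theta$, then
\begin{equation}\label{eq:series}
\int\frac h{s_\zeta}\,dp=4\pi\sum_{k\ge0}(-\zeta^2)^k\int_0^\infty h_{2k+1}(\rho)\,d\rho .
\end{equation}
The norm $\|h\|_W=\sum|h_k|$ is submultiplicative, and $\|h\|_W^2\lesssim\|h\|_{L^2_\theta}\|h\|_{H^1_\theta}$. Hence
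\[
\int_0^\infty\|\hat f\|_W^2\,d\rho\lesssim\|\jx f\|^2,\qquad\|e^{ix\cdot p}-1\|_W\lesssim(\rho|x|)^{1/2}.
\]
By the first bound, $\mathsf K_\zeta:L^{2,2}\to L^{2,-2}$ is holomorphic and uniformly bounded. For Schwartz $f$, the function $\mathsf K_\zeta f(x)$ is continuous for $|\zeta|\le1$ and is $O(\jx^{1/2})$. So $\mathsf K_\zeta$ extends strongly continuously to $|\zeta|\le1$. By approximation, $\mathsf K_\zeta\partial_{(\zeta)}f=f$ whenever $f,\partial_{(\zeta)}f\in L^{2,2}$.

By \eqref{eq:tails}, $b$ is a symbol of order $-1$, uniformly in $x_3$. So $\|\hat b\|_W\lesssim\rho^{-1}\langle\rho\rangle^{-k}$ for all $k$. By \eqref{eq:series},
\[
\Theta(x,\zeta)=(2\pi)^{-2}\int(e^{ix\cdot p}-1)\frac{\hat b}{is_\zeta}\,dp
\]
is smooth in $x$, holomorphic for $|\zeta|<1$ and continuous for $|\zeta|\le1$. It satisfies $\partial_{(\zeta)}\Theta=b$ and $|\Theta|\lesssim|x|^{1/2}$.

\emph{Holomorphic extension of $\mathbf U$.} The solutions $\xi\in\C^2$ of $\n(\zeta)\cdot\xi=\omega$ are $\xi=\omega\n(\zeta)+t\,\n(\zeta)^\perp$ with $t\in\C$. For $0<|\zeta|\le1$ and $|\Im\xi|<\delta_0/8$ put $\Psi=e^{i(\Theta-\xi\cdot x)\Sigma}$, so that $|\Psi^{\pm1}|\lesssim e^{\delta_0|x|/4}$. Define
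\[
\mathbf U^\sharp(\zeta,t)=\Psi^{-1}\big(1+\mathsf K_\zeta\Psi\mathbf d\Psi^{-1}\big)^{-1}\mathsf K_\zeta\Psi\mathbf f .
\]
Since $|x_3|$ is large, the inverse is a uniformly convergent Neumann series in $L^{2,-2}$. So $\mathbf U^\sharp$ is bounded and continuous with values in $L^2_{\rm loc}$, and holomorphic where $|\zeta|<1$.

For $|\zeta|=1$, \eqref{eq:sys} reads $\partial_{(\zeta)}(\Psi\mathbf U)+\Psi\mathbf d\,\mathbf U=\Psi\mathbf f$, and $\Psi\mathbf U$ decays exponentially. Applying $\mathsf K_\zeta$ we find $\mathbf U^\sharp=\mathbf U$ there. Thus for real $|t|\le1$ the difference $\mathbf U^\sharp(\zeta,t)-\mathbf U^\sharp(\zeta,0)$ is holomorphic in a thin annulus and vanishes on its outer circle. Hence it vanishes.

For each $0<|\zeta|<1$ the admissible $t$ form a convex set. It is not empty, because $s_\zeta:\R^2\to\C$ is bijective and so $\xi$ can be taken real. So the open set of admissible $(\zeta,t)$ is connected, and $\partial_t\mathbf U^\sharp=0$ on all of it. Thus $\mathbf U^\sharp$ is a bounded holomorphic function of $\zeta$ alone, and the singularity at $\zeta=0$ is removable.

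Both $U$ and $\bar U$ are therefore boundary values of functions holomorphic in the disc. So $U$ does not depend on $\n$. Since $U=\Pi_\n U=\Pi_{-\n}U$, we get $U=0$. By \eqref{eq:transport}, $\Pi_{\pm\n}\alpha_3\phi=0$. Hence $\phi=0$ for large $|x_3|$, and Lemma \ref{lem:uc} gives $\phi=0$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:nl}

Put $\psi=e^{-i\omega t}(\phi+\eta)$, $A=\A+a$ and $U=(\eta,a,b)$ with $b=\partial_ta$. Then \eqref{MD} becomes $\dot U=\mathcal LU+\mathcal N(U)$. Here $\mathcal N$ is smooth on $\mathcal H^s$ for $s\ge2$ and vanishes to second order at $0$, and $\mathcal L=\mathcal L_0+\mathcal K$ with
\begin{equation}\label{eq:L}
\begin{aligned}
\mathcal L_0U&=\big(-i(H-\omega)\eta,\ b,\ \Delta a+2\mathsf P\Re B^*\eta\big),\\
\mathcal KU&=\big(-i[D_1\eta+D_2\bar\eta-Ba+2\phi(-\Delta)^{-1}\Re\phi^*\eta],\ 0,\ 0\big).
\end{aligned}
\end{equation}
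The triangular operator $\mathcal L_0$ generates a group of polynomial growth, and its domain is $\mathcal H^{s+1}$. The operator $\mathcal K$ is bounded on $\mathcal H^s$ and compact from $\mathcal H^{s+1}$ to $\mathcal H^s$. So $\|e^{t\mathcal L}\|\le Ce^{C|t|}$. On the complexified space, $(w-\mathcal L)^{-1}$ is meromorphic for $\Re w>0$.

We follow the construction of \cite{Gr,DM}. By Theorem \ref{th:spec}, $\mathcal L\Xi=\mu\Xi$ with $\Xi\ne0$ and $\gamma=\Re\mu>0$. Let $U_1=\Re(e^{\mu t}\Xi)$. If $\Re\mu'>0$, the equation $(\partial_t-\mathcal L)U=t^je^{\mu't}f$ is solved by
\[
j!\operatorname{Res}_{w=\mu'}\ e^{wt}(w-\mu')^{-j-1}(w-\mathcal L)^{-1}f,
\]
which is $e^{\mu't}$ times a polynomial in $t$. Expanding $\mathcal N$ by Taylor's formula, we construct real terms $U_2,\dots,U_M$ in turn. Each $U_k$ is a sum of polynomials times $e^{(j\mu+(k-j)\bar\mu)t}$, $0\le j\le k$. The sum $U^M=\sum_{k\le M}U_k$ satisfies
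\[
\mathsf r:=\mathcal LU^M+\mathcal N(U^M)-\dot U^M=O(e^{(M+1/2)\gamma t})\quad\text{as }t\to-\infty .
\]
Choose $M\ge2$ with $M\gamma>C$. For $t_0$ very negative, the equation
\[
U'(t)=\int_{-\infty}^te^{(t-t')\mathcal L}\big[\mathcal N(U^M+U')-\mathcal N(U^M)+\mathsf r\big](t')\,dt'
\]
is a contraction on the set where $\|U'(t)\|_{\mathcal H^s}\le e^{M\gamma t}$ for $t\le t_0$. Then $U=U^M+U'=U_1+O(e^{3\gamma t/2})$ is a nonconstant solution which tends to $0$ exponentially as $t\to-\infty$.

In the rotating frame every point of $\mathcal O$ is an equilibrium. By uniqueness, $(\phi,\A,0)+U(t_0)\notin\mathcal O$. The orbit is closed in $\mathcal H^0$, since translations to infinity tend weakly to $0$ and preserve the norm. So this point has a positive distance from $\mathcal O$. It is reached from the data $(\phi,\A,0)+U(t)$, which tend to $(\phi,\A,0)$ in $\mathcal H^s$ as $t\to-\infty$. A shift of time completes the proof. \qed

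\appendix
\section{Appendix: proof of Lemma \ref{lem:ryd}}

Let $E$ be real and close to $-1$. Put $\mu=1+V-E>0$ and $\mathsf p=\sigma\cdot(p-\A)$. Eliminating the upper two-spinor gives
\begin{equation}\label{eq:schur}
R(E)=\operatorname{diag}(\mu^{-1},0)-S\,P(E)^{-1}S^*,\qquad Sw=(-\mu^{-1}\mathsf p\mu^{1/2}w,\ \mu^{1/2}w),
\end{equation}
whenever the self-adjoint operator
\[
P(E)=\mu^{1/2}\mathsf p\mu^{-1}\mathsf p\mu^{1/2}+1-(E-V)^2=-\Delta+1-E^2+\frac{2EZ}r+Q(E)
\]
is invertible. By \eqref{eq:tails}, $Q(E)$ is a symmetric first order operator with coefficients $O(\jx^{-2})$, apart from a potential $O(1/r)$ at the origin. It is continuous in $E$ as a map $H^{1,-1}\to L^{2,1}$. We write $Q=Q(-1)$.

We will solve $(-\Delta+1-E^2+2EZ/r)w=h$ one spherical harmonic at a time. Let $E=E(\nu')$, $Z'=-EZ$ and $\Lambda=\ell+\frac12$. With $r=e^t$, $w=r^{-1/2}y$ and $h=r^{-5/2}f$, the equation is
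\begin{equation}\label{eq:morse}
-y''+(\Lambda^2-q)y=f,\qquad q=2Z'e^t-(Z'/\nu')^2e^{2t}.
\end{equation}
The $L^2(dt)$ norms of $y$ and $f$ are $\|w/r\|$ and $\|rh\|$.

\begin{lemma}\label{lem:coul}
Let $\mathsf C_n=(-\Delta+1-E^2+2EZ/r)^{-1}$ with $E=E(\nu+n)$. Locally uniformly for $\nu\in(0,1)$, $\mathsf C_n\to\mathsf C(\cot\pi\nu)$ in the norm of operators $L^{2,1}\to H^{1,-1}$. Here $\mathsf C(\tau)=\mathsf C(0)-\tau\Gamma$ is compact and $\Gamma\ge0$. In degree $\ell$, acting on $r$ times the radial part, $\mathsf C(\tau)$ has the kernel
\begin{equation}\label{eq:kernel}
-\pi\,\mathsf j(r_<)\big(\mathsf y(r_>)+\tau\,\mathsf j(r_>)\big),
\end{equation}
where $\mathsf j=\sqrt r\,J_{2\ell+1}(\sqrt{8Zr})$ and $\mathsf y=\sqrt r\,Y_{2\ell+1}(\sqrt{8Zr})$.
\end{lemma}

\begin{proof}
Let $\nu'=\nu+n$. The Morse operator $-\partial_t^2-q$ has the spectrum $[0,\infty)$ together with the eigenvalues $-(\nu'-k-\frac12)^2$, for integers $0\le k<\nu'-\frac12$ \cite{Mo}. Since $\Lambda^2-(\nu'-k-\frac12)^2=(\ell+1+k-\nu')(\ell+\nu'-k)$, we get
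\[
\|y\|\le\big(\Lambda\operatorname{dist}(\nu,\Z)\big)^{-1}\|f\| .
\]
This is a uniform bound, and it is small for large $\ell$.

Now fix $\ell$. Let $b$ be smooth, with $b=0$ for $t\le-1$ and $b=e^{-3t/4}$ for $t\ge0$. By \eqref{eq:morse},
\[
\Re\int(f-\Lambda^2y)(2b\bar y'-\tfrac12b'\bar y)=\int\tfrac12b'|y'|^2+(\tfrac32b'q+bq'+\tfrac14b''')|y|^2 .
\]
For $t\ge0$ we have $\frac32b'q+bq'\le-\frac14Z'e^{t/4}$. Cauchy--Schwarz, with a local elliptic estimate on $[-1,0]$, gives $\int_0^\infty e^{t/4}|y|^2\le C_\ell\|f\|^2$.

The self-adjoint operators $\jx^{-1}\mathsf C_n\jx^{-1}$ are uniformly bounded from $L^2$ to $H^2$, by ellipticity. By the two estimates they map the unit ball into one compact subset of $H^1$. So norm convergence follows from local convergence of the radial kernels. These are built from the Whittaker functions $M_{\nu',\Lambda}$ and $W_{\nu',\Lambda}$ of $2Z'r/\nu'$. By \cite[13.21.1--2]{DLMF}, constant multiples of them converge locally uniformly on $(0,\infty)$ to $\mathsf j$ and $\mathsf y+\cot(\pi\nu)\,\mathsf j$. Since $\mathsf j\mathsf y'-\mathsf j'\mathsf y=1/\pi$, we obtain \eqref{eq:kernel}.
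\end{proof}

The next lemma is of Rellich type, compare \cite[\S14.7]{Ho}.

\begin{lemma}\label{lem:rellich}
Let $h\in L^{2,1}$, $\Gamma h=0$, $w=\mathsf C(0)h$ and $g=h+Qw$. If $g\in\X$, then $w,\nabla w\in\X^1$. If $g=0$, then $h=0$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:carl}
(1+s)^{1/2}\|r^{s-1/2}w\|\le C\|r^{s+1}h\|,\qquad s=0,\tfrac12,1,\dots
\end{equation}
In each spherical harmonic, $\Gamma h=0$ is one continuous linear condition. By density we may take $h$ with compact support in $r>0$. By \eqref{eq:kernel}, $y$ then vanishes for large $t$ and is $O(e^{\Lambda t})$ at $-\infty$. It solves \eqref{eq:morse} with $q=2Ze^t$.

For $s>0$ put $y_s=e^{st}y$ and $\mathsf S=\partial_t^2+s^2-\Lambda^2+q$. Then
\[
\|e^{st}f\|^2=\|\mathsf Sy_s-2sy_s'\|^2\ge-4s\Re\ip{\mathsf Sy_s}{y_s'}=4sZ\int e^t|y_s|^2 ,
\]
which is \eqref{eq:carl}. For $s=0$, pairing with $y'$ gives $Z\int e^t|y|^2\le\|f\|\|y'\|$. Pairing with $y$ then gives $\|y'\|^2\le\|f\|^2+2\|f\|\|y'\|$, and \eqref{eq:carl} follows again.

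Let $\rho=\max(1,r)$ and $m_s=\|\rho^sw\|$, so $m_{-1}<\infty$. Since $P(-1)w=g$, we have $\|\rho^s\nabla w\|\lesssim m_s+|s|m_{s-1}+\|\rho^sg\|$. Insert $h=g-Qw$ in \eqref{eq:carl}. For $s=-\frac12,0,\frac12,\dots$ we get
\[
m_s\le C(2+s)^{-1/2}\big(m_{s-1/2}+(2+s)\,m_{s-3/2}+\|\rho^{s+3/2}g\|\big).
\]
So all $m_s$ are finite. Write $s!$ for the usual extension of the factorial. If $g\in\X$ and $\delta'<\delta_0$, induction gives $m_s\le C_{\delta'}(s+1)!\,\delta'^{-s}$. Hence $w\in\X$, and its derivatives up to order two are in $\X$ by ellipticity.

If $g=0$, induction gives $m_s\le C^{s+2}((s+1)!)^{1/3}$. So $w$ and $\nabla w$ decay faster than any Gaussian in $L^2$. As $(H+1)Sw=0$, Lemma \ref{lem:uc} gives $w=0$, and so $h=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ryd}]
The operator $Q\mathsf C(\tau)$ is compact on $L^{2,1}$. If $w=\mathsf C(\tau)h$ and $g=h+Qw$, the symmetry of $Q$ gives
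\begin{equation}\label{eq:im}
\Im\ip wg=-\Im\tau\,\ip{\Gamma h}h .
\end{equation}
By Lemma \ref{lem:rellich}, $1+Q\mathsf C(\tau)$ is injective for nonreal $\tau$. So its inverse is meromorphic with only real poles. Define $R_\infty(\tau)$ on $H^{1,1}$ by \eqref{eq:schur} at $E=-1$, with $\mathsf C(\tau)(1+Q\mathsf C(\tau))^{-1}$ in place of $P^{-1}$. For $f\in\X^1$, part (b) follows from \eqref{eq:im} and Lemma \ref{lem:rellich} with $g=S^*f$.

Choose $I$ with $\bar I\subset(0,1)$ so that $\cot\pi\nu$ is not a pole for $\nu\in\bar I$. For such $\nu$ and large $n$, Lemma \ref{lem:coul} shows that $1+Q(E)\mathsf C_n$ is invertible. Then $P(E)$ has dense range. It is invertible, because its essential spectrum is positive. By \eqref{eq:schur}, $E(\nu+n)\notin\sigma(H)$ and (a) holds on $\bar I$ for maps $H^{1,1}\to L^{2,-1}$. The identity
\[
R(E)=(H+E)(H^2+1)^{-1}+(E^2+1)R(-i)R(E)R(i)
\]
extends this convergence to $L^{2,1}$, and (b) to $\X$. Indeed $R(\pm i)$ map $L^{2,s}$ to $H^{1,s}$ and $\X$ to $\X^1$.

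Fix $\nu_0\ne\nu_1$ in $I$ and put $E_k=E(\nu_k+n)$. For $\nu$ in a compact subset of $\Omega$ and $E=E(\nu+n)$, we have $|E-E_k|\lesssim n^{-3}$, while $|E_1-E_0|$ and $\operatorname{dist}(E,\sigma(H))$ are $\gtrsim n^{-3}$. So for $t\in\sigma(H)$
\[
\Big|\frac1{t-E}-\frac1{t-E_0}\Big|\lesssim\Big|\frac1{t-E_1}-\frac1{t-E_0}\Big| .
\]
The last difference has a fixed sign, since $E_0$ and $E_1$ lie in the same gap of $\sigma(H)$. By the spectral theorem, $R(E(\nu+n)):L^{2,1}\to L^{2,-1}$ is locally uniformly bounded on $\Omega$. Vitali's theorem gives (a). The identities $R_\infty(\tau)^*=R_\infty(\bar\tau)$ and $(H+1)R_\infty=1$ follow in the limit. If $R_\infty(\tau)f$ does not depend on $\tau$, the first one shows that $\ip{R_\infty f}f$ is real. This completes (b).

For (c), let $f=(H+1)v$, $h\in C_c^\infty$ and $E=E(\nu+n)$ with $\nu\notin\R$. Then
\[
\ip{R(E)h}f=\ip hv+(E+1)\ip{R(E)h}v .
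\]
Here $|E+1|\lesssim n^{-2}$ and $\|R(E)h\|^2=\Im\ip{R(E)h}h/\Im E\lesssim n^3$. So the last term tends to $0$. Hence $v=R_\infty(\tau)f$ for all nonreal $\tau$, and $v\in\X^1$ by (b).
\end{proof}

\end{document}
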